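\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{clm}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\cof}{cof}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\U}{\mathcal U}

\begin{document}

\title{Iterated random forcing and ultrafilters on $\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dow and Guzm\'an showed that P-points exist after a measure algebra adds $\aleph_2$ random reals to a model of CH. We prove that there are none if the random reals are added by a countable support iteration. In fact the iterated random model has no measure zero ultrafilters, and every non-principal ultrafilter on $\omega$ in it is Tukey top. The proof attaches a probability measure to each of a dense set of conditions, and amalgamates two conditions so that infinitely many bits of the second are dictated by the first. We also show that no P-point appears when the model is further extended by a measure algebra of any size.
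\end{abstract}

\maketitle

\section{Introduction}

Shelah proved that the existence of P-points does not follow from ZFC (see~\cite{Sh}). Hru\v s\'ak later asked whether they nevertheless exist in every \emph{canonical model}, that is, in every model obtained by a countable support iteration of length $\omega_2$ of Borel proper posets. As explained in~\cite{CG}, only $\omega^\omega$-bounding posets which add splitting reals need to be considered, and the two classical examples are Silver forcing and random forcing. Chodounsk\'y and Guzm\'an~\cite{CG} answered the question by showing that the Silver model has no P-points. For random reals added by a measure algebra the known results go the other way. The original argument of Cohen~\cite{Co} has a gap, but Dow and Guzm\'an~\cite{DG} proved that there are P-points after fewer than $\aleph_\omega$ random reals are added in this manner to a model of CH. To our knowledge the canonical model for random forcing has remained undecided. Indeed, the Silver model is described in~\cite{CGV} as essentially the only known model without P-points which comes from a definable forcing.

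All ultrafilters below are non-principal ultrafilters on $\omega$. An ultrafilter $\U$ is a \emph{P-point} if each countable subfamily of $\U$ has a pseudo-intersection in $\U$. It is a \emph{measure zero ultrafilter} if for every $F:\omega\to2^\omega$ there is $Y\in\U$ such that the closure of $F[Y]$ is Lebesgue null. This class contains the P-points, as well as the discrete and the scattered ultrafilters (see~\cite{Ba,Br}). Finally, $\U$ is \emph{Tukey top} if it has a subfamily of size $\mathfrak c$ no infinite part of which has its intersection in $\U$ (see~\cite{DT}). Let $\PP$ be the countable support iteration of random forcing of length $\omega_2$.

\begin{theorem}\label{main}
Assume CH. In $V^{\PP}$ the following hold.
\begin{enumerate}[(1)]
\item There are no P-points, and even no measure zero ultrafilters.
\item Every ultrafilter is Tukey top.
\end{enumerate}
\end{theorem}

The consistency of (2) was Isbell's problem, solved by Cancino-Manr\'iquez and Zapletal~\cite{CZ}. Theorem~\ref{main} gives a short new solution, and locates it in one of the classical models. Chodounsk\'y, Guzm\'an and Verner~\cite{CGV} attempted to do this for the Silver models. Their proposed witness consists of one set from each of $\mathfrak c$ many generic partitions of $\omega$ into two pieces, and their argument handles its countable subfamilies indexed by ground model sets. We use the analogous witness, and the next theorem takes care of all countable subfamilies.

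Let $x=\la x_\alpha:\alpha\in A\ra$ be a sequence of elements of $2^\omega$. For finite $K\subseteq A$ and $Y\subseteq\omega$ put $x_K(n)=\la x_\alpha(n):\alpha\in K\ra\in2^K$ and
\[
\tr_K(Y,x)=\{x_K(n):n\in Y\},\qquad d_K(Y,x)=2^{-|K|}\,|\tr_K(Y,x)|.
\]
Observe that
\begin{equation}\label{e.mono}
d_L(Y,x)\le d_K(Y,x)\le 2^{|L\setminus K|}\,d_L(Y,x)\qquad\text{for }K\subseteq L.
\end{equation}
We call $Y$ \emph{null on} $S\subseteq A$, with respect to $x$, if $\inf\{d_K(Y,x):K\in[S]^{<\omega}\}=0$. In $V^\PP$ we take $x$ to be the sequence of generic reals.

\begin{theorem}\label{pairs}
Assume CH. In $V^\PP$, let $\la Y_\delta:\delta<\omega_2\ra$ be subsets of $\omega$ such that each $Y_\delta$ is null on $\omega_2\setminus\delta$. Then $Y_\delta\cap Y_{\delta'}$ is finite for some $\delta<\delta'$.
\end{theorem}

For the proof we take two conditions, describing $Y_\delta$ and $Y_{\delta'}$, which agree on a common initial part of their supports. We cut $\omega$ into intervals and assign to each interval finitely many coordinates of the second condition. On that interval these coordinates are made to follow a pattern which is computed from the coordinates of the first condition, and which keeps $Y_{\delta'}$ away from $Y_\delta$. The patterns are almost uniformly distributed, so imposing them barely disturbs the second condition. Each coordinate receives only finitely many demands, so the iteration can meet all of them, whereas in a measure algebra they would define a null event.

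The device of letting different generic reals control different intervals comes from the arguments of Shelah and of~\cite{CG,CGV}. The use of $\aleph_2$ random reals against special ultrafilters goes back to Kunen~\cite{Ku}, who showed that the measure algebra extension has no selective ultrafilters.

A variation of the argument gives a further result. Let $\BB_\kappa$ be the measure algebra of $2^\kappa$.

\begin{theorem}\label{further}
Assume CH and let $\kappa$ be an infinite cardinal. Then there are no P-points in $V^{\PP*\dot\BB_\kappa}$.
\end{theorem}

Random extensions without P-points were obtained in~\cite{BCM} over specially constructed ground models. In Theorem~\ref{further} only random reals are added, and the continuum can be arbitrarily large.

\medskip

{\it Organization of the paper.} In \S2 we describe $\PP$ in terms of Borel sets and measures. The amalgamation is constructed in \S3. Theorems~\ref{pairs} and~\ref{main} are proved in \S4 and Theorem~\ref{further} in \S5. Some limitations of these results are noted in \S6.

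\section{Borel conditions}

We write $\lambda$ for the uniform probability measure on any finite set or countable product of finite sets. Random forcing consists of the non-null Borel subsets of $2^\omega$, ordered by inclusion modulo null sets. Let $\PP_\beta$, $\beta\le\omega_2$, be the stages of the iteration and let $\dot x_\alpha$ name the random real added at stage $\alpha$. The poset $\PP$ is proper and $\omega^\omega$-bounding. Under CH it preserves cardinals and forces $\mathfrak d=\aleph_1$ and $\cov(\mathcal N)=\mathfrak c=\aleph_2$ (see~\cite{BJ}).

If a condition $r$ forces $\dot x_\gamma\in s(\gamma)$ for all $\gamma\in\supp(s)$, then induction on $\gamma$ gives $r\rest\gamma\le s\rest\gamma$, so $r\le s$. Thus for a generic $G_\beta\subseteq\PP_\beta$ and $s\in\PP_\beta$,
\begin{equation}\label{e.member}
s\in G_\beta\iff x_\gamma\in s(\gamma)^{G_\gamma}\text{ for all }\gamma\in\supp(s),
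\end{equation}
and a condition which forces $s\in\dot G_\beta$ extends $s$.

For countable $A\subseteq\omega_2$ let $X_A$ be the compact metrizable space $(2^\omega)^A$. For $x\in X_A$ and an ordinal $\beta$ we abbreviate $x\rest(A\cap\beta)$ to $x\rest\beta$. Borel sets and functions are reinterpreted in generic extensions as usual. When a function on $X_A$ is applied to a longer sequence, the sequence is first restricted to $A$.

\begin{definition}
A \emph{Borel condition} with countable domain $A\subseteq\omega_2$ is a sequence $q=\la Q_\alpha:\alpha\in A\ra$ of Borel sets $Q_\alpha\subseteq X_{A\cap\alpha}\times2^\omega$ such that every section $Q_\alpha(y)$, $y\in X_{A\cap\alpha}$, is non-null. We put
\[
[q]=\{x\in X_A:\ x_\alpha\in Q_\alpha(x\rest\alpha)\text{ for all }\alpha\in A\}.
\]
\end{definition}

The requirement on the sections is $\mathbf\Pi^1_1$, hence absolute. So we may identify $q$ with the element of $\PP$ whose value at $\alpha\in A$ is the name $Q_\alpha(\dot x\rest(A\cap\alpha))$ and which is trivial elsewhere. The next lemma is a version of a well-known representation of definable iterations (see~\cite{Za}). We include the proof, which follows the usual proof that properness is preserved.

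\begin{lemma}\label{l.dense}
Let $p\in\PP$, let $\tau$ be a name for an element of $\omega^\omega$ and let $S\subseteq\omega_2$ be countable. There are a Borel condition $q\le p$ with domain $A\supseteq S$ and a Borel function $T:X_A\to\omega^\omega$ such that $q\Vdash\tau=T(\dot x\rest A)$.
\end{lemma}

\begin{proof}
Let $\PP^c_\beta$ be the dense set of conditions in $\PP_\beta$ all of whose values are names for closed sets. We may assume that $p\in\PP^c_{\omega_2}$. Take a countable $N\prec H(\chi)$, with $\chi$ large, containing $\PP,p,\tau,S$, and put $A=N\cap\omega_2$.

For $\beta\in A\cup\{\omega_2\}$ and $y\in X_{A\cap\beta}$ define $\Gamma_\beta(y)$ by recursion on $\beta$. It consists of those $s\in\PP^c_\beta\cap N$ such that for all $\gamma\in\supp(s)$ and $n\in\omega$, some member of $\Gamma_\gamma(y\rest\gamma)$ forces that $s(\gamma)$ has an element extending $y_\gamma\rest n$. Each set $\{y:s\in\Gamma_\beta(y)\}$ is Borel. By~\eqref{e.member} and induction, every $(N,\PP_\beta)$-generic condition forces $\Gamma_\beta(\dot x)=\dot G_\beta\cap\PP^c_\beta\cap N$.

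\begin{clm}
Let $\alpha\le\beta$ be in $A\cup\{\omega_2\}$ and let $\pi:X_{A\cap\alpha}\to\PP^c_\beta\cap N$ be Borel. Let $q$ be an $(N,\PP_\alpha)$-generic Borel condition with domain $A\cap\alpha$ which forces $\pi(\dot x)\rest\alpha\in\dot G_\alpha$. Then $q$ is an initial segment of an $(N,\PP_\beta)$-generic Borel condition with domain $A\cap\beta$ which forces $\pi(\dot x)\in\dot G_\beta$.
\end{clm}

We argue by induction on $\beta$, and may assume $\alpha<\beta$. Let $\beta=\gamma+1$. Use the inductive hypothesis to continue $q$ up to $\gamma$. Let $Q_\gamma(y)$ be the closed set of all $v\in2^\omega$ such that for every $n$, some member of $\Gamma_\gamma(y)$ forces that $\pi(y)(\gamma)$ has an element extending $v\rest n$. If this set is null, replace it by $2^\omega$. The resulting condition forces $\pi(\dot x)\in\dot G_\beta$, and it is generic since random forcing is ccc.

Let $\beta$ be a limit. Take $\alpha=\alpha_0<\alpha_1<\cdots$ cofinal in $A\cap\beta$, and list as $\la D_n:n\in\omega\ra$ the dense subsets of $\PP^c_\beta$ which belong to $N$. Put $q_0=q$ and $\pi_{-1}=\pi$. Suppose that $q_n$ is a generic Borel condition with domain $A\cap\alpha_n$ forcing $\pi_{n-1}(\dot x)\rest\alpha_n\in\dot G_{\alpha_n}$. For $y\in X_{A\cap\alpha_n}$ let $\pi_n(y)$ be the first $s\in D_n\cap N$, in a fixed enumeration of $N$, such that $s\le\pi_{n-1}(y)$ and $s\rest\alpha_n\in\Gamma_{\alpha_n}(y)$. If there is none, put $\pi_n(y)=\pi_{n-1}(y)$. The map $\pi_n$ is Borel, and by genericity $q_n$ forces that such an $s$ exists. Obtain $q_{n+1}$ from the inductive hypothesis applied to $q_n$ and $y\mapsto\pi_n(y)\rest\alpha_{n+1}$.

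The union of the $q_n$ forces $\pi_n(\dot x)\rest\alpha_m\in\dot G_{\alpha_m}$ for all $m\ge n$. Since the supports of the values of $\pi_n$ lie in $A\cap\beta$, by~\eqref{e.member} it forces $\pi_n(\dot x)\in\dot G_\beta\cap D_n\cap N$. This proves the Claim.

Apply the Claim with $\alpha=0$, $\beta=\omega_2$ and $\pi$ constantly $p$ to get $q\le p$. Let $T(y)(n)$ be the least $m$ such that a member of $\Gamma_{\omega_2}(y)$ forces $\tau(n)=m$, and $0$ if there is no such $m$.
\end{proof}

\begin{definition}\label{d.measure}
Let $q$ be a Borel condition with domain $A$. The probability measure $\mu_q$ on $X_A$ is obtained by choosing the coordinates in increasing order, where given $x\rest\alpha$ the coordinate $x_\alpha$ has law $\lambda(\,\cdot\mid Q_\alpha(x\rest\alpha))$. At limit stages one applies the Kolmogorov extension theorem.
\end{definition}

Clearly $\mu_q([q])=1$. The following lemma lets us produce conditions by estimating probabilities.

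\begin{lemma}\label{l.positive}
Let $q$ be a Borel condition with domain $A$ and let $E\subseteq X_A$ be Borel. If $\mu_q(E)>0$, then some $r\le q$ forces $\dot x\rest A\in E$. Consequently, if $q\Vdash\dot x\rest A\in E$, then $\mu_q(E)=1$.
\end{lemma}

\begin{proof}
Choose $\eta_\alpha>0$ with $\sum_{\alpha\in A}\eta_\alpha<\mu_q(E)/3$, and then $m_\alpha>0$ with $\mu_q\{x:\lambda(Q_\alpha(x\rest\alpha))<m_\alpha\}<\eta_\alpha$. There is a compact $L_0\subseteq E\cap[q]$ with $\mu_q(L_0)>\mu_q(E)/3$ such that $\lambda(Q_\alpha(x\rest\alpha))\ge m_\alpha$ for all $x\in L_0$ and $\alpha\in A$.

For compact $L\subseteq X_A$ and $y\in X_{A\cap\alpha}$ let $L^\alpha(y)=\{x_\alpha:x\in L,\ x\rest\alpha=y\}$. These are the sections of a compact set, so $y\mapsto\lambda(L^\alpha(y))$ is upper semicontinuous. List $A$ as $\la\alpha_n:n\in\omega\ra$, with each element repeated infinitely often, and define compact sets
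\[
L_{n+1}=\{x\in L_n:\ \lambda(L_n^{\alpha_n}(x\rest\alpha_n))\ge m_{\alpha_n}\eta_{\alpha_n}\},\qquad L=\bigcap_nL_n.
\]
Fix $\alpha$ and $y\in X_{A\cap\alpha}$. Among the steps $n$ with $\alpha_n=\alpha$, at most one removes points extending $y$, since it removes all that remain. If there is such a step, then the $\alpha$-th coordinates of the removed points form a set of measure less than $m_\alpha\eta_\alpha$, while $\lambda(Q_\alpha(y))\ge m_\alpha$. Integrating over $y$, we see that all steps with $\alpha_n=\alpha$ together remove a set of $\mu_q$-measure at most $\eta_\alpha$. Hence $L\ne\emptyset$.

For $x\in L$, compactness gives $L^\alpha(x\rest\alpha)=\bigcap_nL_n^\alpha(x\rest\alpha)$, so this set has measure at least $m_\alpha\eta_\alpha$. Let $r$ be the Borel condition whose section at $\alpha$ over $y$ is $L^\alpha(y)$ if this set is nonempty, and $Q_\alpha(y)$ otherwise. Since $L\subseteq[q]$, we have $r\le q$. If $x\in[r]$, then every $x\rest\beta$ extends to a point of $L$, by induction on $\beta$ with compactness at limits. So $[r]\subseteq L\subseteq E$. This inclusion is absolute, and $r$ forces $\dot x\rest A\in[r]$.
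\end{proof}

\section{Amalgamation with prescribed bits}

\subsection{Almost uniform variables}
All random variables take values in Polish spaces. We use the total variation distance $\|\mu-\nu\|=\sup_E|\mu(E)-\nu(E)|$ and the following elementary properties of it.
\begin{enumerate}[(a)]
\item Applying the same Markov kernel, in particular the same Borel map, to two measures does not increase their distance.
\item For kernels $k,l$ we have $\|\mu\otimes k-\nu\otimes l\|\le\|\mu-\nu\|+\int\|k_y-l_y\|\,d\mu(y)$. Equality holds if $\mu=\nu$ and the kernels map into a finite set.
\item If a countable index set is the union of a chain of subsets, then the distance of two measures on the product is the supremum of the distances of their marginals on these subsets.
\end{enumerate}

\begin{definition}
Let $Z$ take values in a finite set or a countable product of finite sets. We say that $Z$ is \emph{$\eps$-uniform over} $W$ if the law of $(W,Z)$ is within $\eps$ of the product of the law of $W$ with $\lambda$.
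\end{definition}

Suppose that $Z$ is $\eps$-uniform over $W$. By (a), it is $\eps$-uniform over any Borel function of $W$. Also $h(W,Z)$ is $\eps$-uniform over $W$, provided that $h$ is Borel and each $h(w,\cdot)$ carries the uniform measure to the uniform measure. By (a), (c) and the triangle inequality we have the following.
\begin{enumerate}[(a)]
\setcounter{enumi}{3}
\item If each $Z_k$ is $\eps_k$-uniform over $(W,Z_0,\dots,Z_{k-1})$, then $\la Z_k:k\in\omega\ra$ is $(\sum_k\eps_k)$-uniform over $W$.
\end{enumerate}

For $w\subseteq\omega$ write $x_\alpha[w]=\la x_\alpha(n):n\in w\ra$ and $x_K[w]=\la x_K(n):n\in w\ra$. For $w=[n,m)$ we write $x_K[n,m)$. The variable $u$ in the next lemma is needed only in \S5.

\begin{lemma}\label{l.far}
Let $q$ be a Borel condition with domain $A$, let $\delta$ be an ordinal and let $K\subseteq A\setminus\delta$ be finite. Let $x$ have law $\mu_q$, let $u$ be independent of $x$, and let $\theta$ be a Borel function of $(x,u)$ with finitely many values. Let $\eps>0$. Then for all sufficiently large $n$ and all $m>n$, the variable $x_K[n,m)$ is $\eps$-uniform over $(x\rest\delta,u,\theta,x_K[0,n))$.
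\end{lemma}

\begin{proof}
Let $W=(x\rest\delta,u)$ and let $\rho$ be the product of the law of $W$ with $\lambda$ on $X_K$. The law of $(W,x\rest K)$ is absolutely continuous with respect to $\rho$. We check this by induction on $|K|$. Let $\alpha=\max K$ and let $H$ be $\rho$-null. By Fubini's theorem and the inductive hypothesis, the section of $H$ over $(W,x\rest(K\cap\alpha))$ is almost surely $\lambda$-null. Given $(x\rest\alpha,u)$, the law of $x_\alpha$ is absolutely continuous. So $(W,x\rest K)\notin H$ almost surely.

For each value $i$ of $\theta$, let $\varphi_i$ be the $\rho$-density of the law of $(W,x\rest K)$ restricted to the event $\theta=i$. Let $\varphi_{i,n}$ be its conditional expectation under $\rho$ given $(W,x_K[0,n))$. By martingale convergence, $\sum_i\|\varphi_i-\varphi_{i,n}\|_{L^1(\rho)}<\eps$ for all large $n$. The densities $\varphi_{i,n}$ therefore define a law for $(W,\theta,x\rest K)$ within $\eps$ of the true one. Under this law $(W,\theta,x_K[0,n))$ has its true distribution, and $x_K[n,m)$ is uniform and independent of it.
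\end{proof}

\subsection{Prescribing finitely many bits in each coordinate}

\begin{definition}\label{d.prescribe}
Let $q$ be a Borel condition with domain $A$, let $S\subseteq A$, and let $w_\alpha\subseteq\omega$ be a finite interval for each $\alpha\in S$. Put $\Omega=\prod_{\alpha\in S}2^{w_\alpha}$ and $Z(x)=\la x_\alpha[w_\alpha]:\alpha\in S\ra$. For $z\in\Omega$ define a Borel condition $q^z\le q$ by
\[
Q^z_\alpha(y)=\{v\in Q_\alpha(y):v\rest w_\alpha=z_\alpha\}
\]
if $\alpha\in S$ and this set is non-null, and $Q^z_\alpha(y)=Q_\alpha(y)$ otherwise. The intervals $\la w_\alpha:\alpha\in S\ra$ are \emph{$\eps$-free for} $q$ if the following laws on $\Omega\times X_A$ are within $\eps$ of each other:
\begin{enumerate}[(i)]
\item the law of $(Z(x),x)$, where $x$ has law $\mu_q$;
\item the law of $(z,x)$, where $z$ is uniform and, given $z$, $x$ has law $\mu_{q^z}$.
\end{enumerate}
\end{definition}

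\begin{lemma}\label{l.free}
Given $q$, $S$ and $\eps>0$, there are integers $N_\alpha$, $\alpha\in S$, such that any intervals $\la w_\alpha:\alpha\in S\ra$ with $\min w_\alpha\ge N_\alpha$ are $\eps$-free for $q$.
\end{lemma}

\begin{proof}
Choose $\eta_\alpha>0$ with $\sum_{\alpha\in S}\eta_\alpha\le\eps$. By Lemma~\ref{l.far} there is $N_\alpha$ such that $x_\alpha[w_\alpha]$ is $\eta_\alpha$-uniform over $x\rest\alpha$ whenever $\min w_\alpha\ge N_\alpha$. Let $k_{\alpha,y}$ be the law of $v\rest w_\alpha$ under $\lambda(\,\cdot\mid Q_\alpha(y))$. By the equality in (b),
\[
\int\|k_{\alpha,x\rest\alpha}-\lambda\|\,d\mu_q(x)\le\eta_\alpha.
\]
Both laws in Definition~\ref{d.prescribe} can be generated coordinate by coordinate. Suppose that $y=x\rest\alpha$ has been chosen. If $\alpha\notin S$, both use the same kernel for $x_\alpha$. If $\alpha\in S$, then law (i) draws $z_\alpha$ from $k_{\alpha,y}$ and law (ii) draws it from $\lambda$. After that, both draw $x_\alpha$ from $\lambda(\,\cdot\mid Q^z_\alpha(y))$. By (b) at successors and (c) at limits, the marginals of the two laws on the coordinates below $\beta$ are within $\sum_{\alpha\in S\cap\beta}\eta_\alpha$ of each other, for every $\beta$.
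\end{proof}

\subsection{The amalgam}

\begin{definition}
Borel conditions $q,q'$ with domains $A,A'$ are \emph{aligned} if there are ordinals $\delta<\delta'$ such that $A\subseteq\delta'$, the sets $A\cap\delta$ and $A'\cap\delta'$ are the same set $R$, and $Q_\alpha=Q'_\alpha$ for $\alpha\in R$. We call $R$ the \emph{root}.

Suppose in addition that we are given $S\subseteq A'\setminus R$, intervals $\la w_\alpha:\alpha\in S\ra$, and a Borel map $\zeta:X_A\to\Omega$. The \emph{$\zeta$-amalgam} of $q$ and $q'$ is the Borel condition with domain $A\cup A'$ which agrees with $q$ on $A$, and whose section at $\alpha\in A'\setminus R$ over $y$ is
\[
(Q')^{\zeta(y\rest A)}_\alpha\bigl(y\rest(A'\cap\alpha)\bigr).
\]
\end{definition}

This makes sense because all of $A$ lies below $A'\setminus R$. The amalgam extends both $q$ and $q'$.

\begin{lemma}\label{l.amalgam}
Let $r$ be the $\zeta$-amalgam of $q$ and $q'$, and let $x$ have law $\mu_r$.
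\begin{enumerate}[(1)]
\item The law of $x\rest A$ is $\mu_q$. The conditional law of $x\rest A'$ given $x\rest A$ is $\nu_{x\rest R,\zeta(x)}$, for a kernel $\nu$ which does not depend on the map $\zeta$.
\item Suppose that the intervals are $\eps$-free for $q'$ and that $\zeta(x)$ is $\eps$-uniform over $x\rest R$. Then for every Borel $E'\subseteq X_{A'}$,
\[
\mu_r\{x:\ x\rest A'\in E'\text{ and }Z(x)=\zeta(x)\}\ge\mu_{q'}(E')-2\eps.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in X_R$ and $z\in\Omega$ let $\nu_{y,z}$ be the law on $X_{A'}$ obtained by starting from $y$ and continuing the recursion of Definition~\ref{d.measure} for $(q')^z$. Then (1) is immediate from the definitions.

Let $\mu$ be the common marginal of $\mu_q$ and $\mu_{q'}$ on $X_R$. The law of $(x\rest R,\zeta(x))$ is within $\eps$ of $\mu\otimes\lambda$. Apply the kernel $\nu$ to both, retaining the $\Omega$-coordinate. The first becomes the law of $(\zeta(x),x\rest A')$, and the second becomes law (ii) of Definition~\ref{d.prescribe} for $q'$. So the law of $(\zeta(x),x\rest A')$ is within $2\eps$ of law (i). Under law (i) the set $\{(z,x'):x'\in E',\ Z(x')=z\}$ has measure $\mu_{q'}(E')$.
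\end{proof}

\section{Ultrafilters in the iterated random model}

\begin{lemma}\label{l.aligned}
Assume CH, and let $q_\delta$, $\delta<\omega_2$, be Borel conditions. Then there are $\delta<\delta'$ which witness that $q_\delta$ and $q_{\delta'}$ are aligned.
\end{lemma}

\begin{proof}
Let $A_\delta$ be the domain of $q_\delta$. By Fodor's lemma there is $\gamma<\omega_2$ such that $A_\delta\cap\delta\subseteq\gamma$ for stationarily many $\delta$ of cofinality $\omega_1$. By CH there are only $\aleph_1$ Borel conditions with domain contained in $\gamma$. So the restriction of $q_\delta$ to $A_\delta\cap\delta$ is the same for unboundedly many $\delta$. Take two of these, $\delta<\delta'$, with $A_\delta\subseteq\delta'$.
\end{proof}

For the rest of the paper let $\eps_k=2^{-k-4}$ and $\eps=\sum_k\eps_k=1/8$.

\begin{proof}[Proof of Theorem~\ref{pairs}]
Let $p$ force that each $\dot Y_\delta$ is null on $\omega_2\setminus\delta$. Being null is witnessed by countably many coordinates. By properness and Lemma~\ref{l.dense}, for each $\delta$ there are a Borel condition $q_\delta\le p$ with domain $A_\delta$, an infinite $S_\delta\subseteq A_\delta\setminus\delta$, and a Borel map $Y_\delta:X_{A_\delta}\to\mathcal P(\omega)$ such that $q_\delta$ forces that $\dot Y_\delta$ equals $Y_\delta(\dot x)$ and is null on $S_\delta$. By Lemma~\ref{l.positive}, $Y_\delta(x)$ is null on $S_\delta$ with respect to $x$ for $\mu_{q_\delta}$-almost every $x$.

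Take $\delta<\delta'$ as in Lemma~\ref{l.aligned}, with root $R$. Denote the corresponding objects by $q,A,S,Y$ and $q',A',S',Y'$.

\medskip
\noindent\emph{Patterns which $Y'$ avoids.} By~\eqref{e.mono}, a set which is null on $S'$ is null on every cofinite subset of $S'$. By bounded convergence we can thus choose pairwise disjoint nonempty finite sets $K'_k\subseteq S'$ with
\[
\int d_{K'_k}(Y'(x),x)\,d\mu_{q'}(x)\le\eps_k.
\]
The left side is the average over $t\in2^{K'_k}$ of the probability that $t\in\tr_{K'_k}(Y'(x),x)$. Fix $t_k\in2^{K'_k}$ for which this probability is at most $\eps_k$. Then
\[
E'=\{x\in X_{A'}:\ t_k\notin\tr_{K'_k}(Y'(x),x)\text{ for all }k\}
\]
satisfies $\mu_{q'}(E')\ge1-\eps$.

\medskip
\noindent\emph{Sending $Y$ to these patterns.} Choose finite sets $K_0\subseteq K_1\subseteq\dots\subseteq S$ such that $|K_k|\ge|K'_k|$ and the event $d_{K_k}(Y(x),x)>2^{-|K'_k|}$ has $\mu_q$-measure at most $\eps_k$. Put $C_k(x)=\tr_{K_k}(Y(x),x)$. Then
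\[
E=\{x\in X_A:\ |C_k(x)|\le2^{|K_k|-|K'_k|}\text{ for all }k\}
\]
satisfies $\mu_q(E)\ge1-\eps$. For each $C\subseteq2^{K_k}$ fix a map $\sigma_{k,C}:2^{K_k}\to2^{K'_k}$ all of whose fibers have size $2^{|K_k|-|K'_k|}$. If $|C|$ does not exceed this number, choose the map so that it sends all of $C$ to $t_k$.

\medskip
\noindent\emph{The intervals.} Let $N_\alpha$ be given by Lemma~\ref{l.free} for $q'$, $\bigcup_kK'_k$ and $\eps$. Using Lemma~\ref{l.far}, choose $n_0<n_1<\cdots$ such that $n_k\ge N_\alpha$ for $\alpha\in K'_k$ and such that under $\mu_q$, for every $m>n_k$, the variable $x_{K_k}[n_k,m)$ is $\eps_k$-uniform over
\[
W_k=\bigl(x\rest R,\ C_0(x),\dots,C_k(x),\ x_{K_k}[0,n_k)\bigr).
\]
Let $w_\alpha=[n_k,n_{k+1})$ for $\alpha\in K'_k$. These intervals are $\eps$-free for $q'$. Identify $\Omega$ with $\prod_k(2^{K'_k})^{[n_k,n_{k+1})}$ and define $\zeta=\la\zeta_k:k\in\omega\ra:X_A\to\Omega$ by
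\[
\zeta_k(x)(n)=\sigma_{k,C_k(x)}\bigl(x_{K_k}(n)\bigr)\qquad(n_k\le n<n_{k+1}).
\]
Each $\sigma_{k,C}$ carries the uniform measure to the uniform measure, so $\zeta_k$ is $\eps_k$-uniform over $W_k$. The variables $\zeta_0,\dots,\zeta_{k-1}$ are functions of $W_k$. By (d), $\zeta$ is $\eps$-uniform over $x\rest R$.

\medskip
\noindent\emph{The extension of $p$.} Let $r$ be the $\zeta$-amalgam of $q$ and $q'$. By Lemma~\ref{l.amalgam}, the set of $x$ with $x\rest A\in E$, $x\rest A'\in E'$ and $Z(x)=\zeta(x)$ has $\mu_r$-measure at least $1-4\eps=1/2$. Take such an $x$, and let $n\in Y(x)\cap[n_k,n_{k+1})$. Then $x_{K_k}(n)\in C_k(x)$, so
\[
x_{K'_k}(n)=\zeta_k(x)(n)=t_k\notin\tr_{K'_k}(Y'(x),x).
\]
Hence $n\notin Y'(x)$. Thus the Borel set $\{x:Y(x)\cap Y'(x)\subseteq n_0\}$ has positive $\mu_r$-measure. By Lemma~\ref{l.positive}, some extension of $r$, and so of $p$, forces that $\dot Y_\delta\cap\dot Y_{\delta'}$ is finite.
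\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Work in $V^\PP$ and let $\U$ be an ultrafilter. Any two members of $\U$ have infinite intersection. So by Theorem~\ref{pairs} there is $\delta<\omega_2$ such that no member of $\U$ is null on $\omega_2\setminus\delta$.

Define $F:\omega\to2^\omega$ by $F(n)(i)=x_{\delta+i}(n)$. The closure of $F[Y]$ has measure $\inf_kd_{[\delta,\delta+k)}(Y,x)$, which is positive for every $Y\in\U$. So $\U$ is not a measure zero ultrafilter.

For $\alpha\ge\delta$ let $U_\alpha$ be whichever of $x_\alpha^{-1}\{0\}$ and $x_\alpha^{-1}\{1\}$ belongs to $\U$. These are $\aleph_2=\mathfrak c$ distinct sets. Suppose that $S\subseteq\omega_2\setminus\delta$ is infinite and $Y\subseteq^*U_\alpha$ for all $\alpha\in S$. For finite $K\subseteq S$ the function $x_K$ is constant on $Y$ apart from finitely many points, say $m$ of them. Hence
\[
d_L(Y,x)\le2^{-|K|}+m\,2^{-|L|}\qquad\text{for finite }L\text{ with }K\subseteq L\subseteq S.
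\]
So $Y$ is null on $S$, and $Y\notin\U$. We have shown that no infinite subfamily of $\{U_\alpha:\alpha\ge\delta\}$ has a pseudo-intersection in $\U$. Therefore $\U$ is not a P-point, and it is Tukey top.
\end{proof}

\section{Adding further random reals}

In an extension by $\PP*\dot\BB_\kappa$ the sets $C_k(x)$ above would depend on the generic for $\dot\BB_\kappa$, which the map $\zeta$ cannot use. For P-points we can replace the maps $\sigma_{k,C}$ by randomly chosen translations.

\begin{proof}[Proof of Theorem~\ref{further}]
Let $\dot u$ name the generic element of $2^\kappa$. We first extend Lemma~\ref{l.positive}.
\begin{itemize}
\item[($*$)] Let $r$ be a Borel condition with domain $D$, let $I\subseteq\kappa$ be countable, and let $E\subseteq X_D\times2^I$ be Borel with $(\mu_r\otimes\lambda)(E)>0$. Then some condition below $(r,1)$ forces $(\dot x\rest D,\dot u\rest I)\in E$.
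\end{itemize}
Indeed, by Fubini's theorem and Lemma~\ref{l.positive}, some extension of $r$ forces that the section of $E$ over $\dot x\rest D$ is non-null. Use this section as the second coordinate.

Suppose that the theorem fails. Since measure algebras $\BB_\kappa$ are weakly homogeneous, there are $p\in\PP$ and a name $\dot\U$ such that $(p,1)$ forces that $\dot\U$ is a P-point. For each $\delta<\omega_2$ choose names $\dot f_\delta$ and $\dot Y_\delta$ such that $(p,1)$ forces $\dot f_\delta\in2^\omega$, $\dot Y_\delta\in\dot\U$ and
\begin{equation}\label{e.conv}
\text{for every }i,\quad\dot x_{\delta+i}(n)=\dot f_\delta(i)\ \text{ for all but finitely many }n\in\dot Y_\delta.
\end{equation}
A $\BB_\kappa$-name for a real is given by an almost everywhere convergent sequence of continuous functions of countably many coordinates of $\dot u$. By properness these coordinates can be covered by a countable $I_\delta\in V$, and then the sequence is coded by a real of $V^\PP$. So Lemma~\ref{l.dense} gives a Borel condition $q_\delta\le p$ with domain $A_\delta\supseteq[\delta,\delta+\omega)$, and Borel functions $f_\delta,Y_\delta$ on $X_{A_\delta}\times2^{I_\delta}$ which represent $\dot f_\delta,\dot Y_\delta$ below $(q_\delta,1)$. By ($*$), they satisfy~\eqref{e.conv} almost everywhere.

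Take $\delta<\delta'$ as in Lemma~\ref{l.aligned}, with root $R$, and write $q,f,Y$ and $q',f',Y'$ for the corresponding objects. Let $u$ be uniform in $2^{I_\delta\cup I_{\delta'}}$ and independent of $x$. Fix pairwise disjoint $J_k\subseteq\omega$ with $|J_k|=k+4$. Define elements of the group $2^{J_k}$, with addition modulo $2$, by
\[
f_k=f\rest J_k,\qquad v_k(n)=\la x_{\delta+i}(n):i\in J_k\ra,
\]
and define $f'_k$ and $v'_k(n)$ likewise from $f'$ and $\delta'$. By~\eqref{e.conv} and Lemmas~\ref{l.far} and~\ref{l.free}, there are $n_0<n_1<\cdots$ with the following properties.
\begin{enumerate}[(i)]
\item With $\mu_q\otimes\lambda$-probability at least $1-\eps_k$, we have $v_k(n)=f_k$ for all $n\in Y\setminus n_k$. The same holds for the primed objects.
\item $Z_k=\la v_k(n):n_k\le n<n_{k+1}\ra$ is $\eps_k$-uniform over
\[
(x\rest R,\ u,\ f_0,\dots,f_k,\ Z_0,\dots,Z_{k-1}).
\]
\item The intervals $w_{\delta'+i}=[n_k,n_{k+1})$, for $i\in J_k$ and $k\in\omega$, are $\eps$-free for $q'$.
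\end{enumerate}
For $e\in\prod_k2^{J_k}$ put $\zeta^e_k(x)(n)=v_k(n)+e_k$ for $n_k\le n<n_{k+1}$. Then $\zeta^e$ is $\eps$-uniform over $x\rest R$, by (ii) and (d). Let $r_e$ be the $\zeta^e$-amalgam of $q$ and $q'$. Apply Lemma~\ref{l.amalgam} for each value of $u$ and integrate. We find that with $\mu_{r_e}\otimes\lambda$-probability at least $1-4\eps=1/2$, all the events in (i) occur and
\begin{equation}\label{e.link}
v'_k(n)=v_k(n)+e_k\qquad\text{for all }k\text{ and }n\in[n_k,n_{k+1}).
\end{equation}

Now choose $e$ uniformly at random, and then $(x,u)$ according to $\mu_{r_e}\otimes\lambda$. We claim that $f'_k=f_k+e_k$ with probability at most $3\eps_k$. By (ii) and (d), $\la Z_j:j\ge k\ra$ is $2\eps_k$-uniform over $(x\rest R,u,f_k,Z_0,\dots,Z_{k-1})$. Since $e$ is independent of $(x\rest A_\delta,u)$, the sequence $\la\zeta^e_j(x):j\ge k\ra$ is $2\eps_k$-uniform over
\[
(e,\ x\rest R,\ u,\ f_k,\ Z_0,\dots,Z_{k-1}).
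\]
For $j<k$ the variable $\zeta^e_j(x)$ depends only on $Z_j$ and $e_j$. So $e_k$ is $2\eps_k$-uniform over $(x\rest R,u,f_k,\zeta^e(x))$. Here we use that $\zeta^e(x)$ is exactly uniform and independent of $(x\rest R,u,f_k)$. By Lemma~\ref{l.amalgam}(1), $f'_k$ is obtained from $(x\rest R,u,\zeta^e(x))$ by a fixed kernel. Hence $e_k$ is $2\eps_k$-uniform over $(f_k,f'_k)$, and the probability in question is at most $2\eps_k+2^{-|J_k|}=3\eps_k$.

Since $3\eps<1/2$, there is $e$ such that with positive $\mu_{r_e}\otimes\lambda$-probability the events in (i) and~\eqref{e.link} occur, and $f'_k\ne f_k+e_k$ for all $k$. On this event a point $n\in Y\cap Y'\cap[n_k,n_{k+1})$ would give
\[
f'_k=v'_k(n)=v_k(n)+e_k=f_k+e_k,
\]
so $Y\cap Y'\subseteq n_0$. By ($*$), some condition below $(r_e,1)\le(p,1)$ forces that two members of $\dot\U$ have finite intersection, a contradiction.
\end{proof}

\section{Concluding remarks}

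Measure cannot be replaced by category in Theorem~\ref{main}(1). Brendle~\cite{Br} showed that if $\cof(\mathcal M)=\mathfrak c$, then every filter generated by fewer than $\mathfrak c$ sets extends to a nowhere dense ultrafilter. This hypothesis holds in $V^\PP$, since $\cov(\mathcal N)=\mathfrak c$ there. So nowhere dense ultrafilters can exist generically while there is no measure zero ultrafilter. The model also contains Q-points, because $\mathfrak d=\aleph_1$.

The derivation of Theorem~\ref{main} from Theorem~\ref{pairs} applies to any $\omega_2$-sequence of reals. In view of~\cite{DG}, Theorem~\ref{pairs} therefore fails for every such sequence in $V^{\BB_{\omega_2}}$. Over a model of CH, the existence of a P-point thus separates the two standard ways of adding $\aleph_2$ random reals.

Our proof depends on Lemma~\ref{l.far}, which has no counterpart for Silver forcing, since a Silver condition can decide arbitrarily long intervals. It does not answer the question of~\cite{CGV} about Tukey types in the Silver models.

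\end{document}
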